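\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ua}{\underline{a}}
\newcommand{\uk}{\underline{\kappa}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
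\title{\textsc{Finite slope Eisenstein congruences for $\mathrm{U}(r,s)$ and the Bloch--Kato conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a tempered holomorphic cuspidal representation of a unitary group of arbitrary signature over a totally real field. Let $M$ be a critical twist of weight $-1$ of its $p$-adic Galois representation, not necessarily conjugate self-dual. We prove that if the central $L$-value vanishes, then the Bloch--Kato Selmer group of $M$ is nonzero. We assume that $p$ is odd, unramified and split, and that $M$ has a regular non-critical refinement for one maximal parabolic subgroup at $p$. For every $\pi$ and every such twist this holds for a set of primes of positive density. The result contains a theorem of X.~Wan and removes its four hypotheses: ordinarity, residual irreducibility, the exclusion of the Hodge--Tate weights $0$ and $1$, and the quasi-splitness condition. The proof uses $p$-adic Eisenstein series on $\mathrm{U}(r+k,s+k)$ for large $k$.
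\end{abstract}

\section{Introduction}
Zeros of motivic $L$-functions are expected to be accounted for by Galois cohomology. For elliptic curves this is part of the conjecture of Birch and Swinnerton-Dyer. At the center of a general functional equation the prediction of Bloch and Kato \cite{BK} is as follows.

\begin{conjecture}
Let $M$ be a geometric $p$-adic representation of the Galois group of a number field $\K$, pure of weight $-1$. Then $\mathrm{ord}_{z=0}L(M^\vee(1),z)=\dim H^1_f(\K,M)$.
\end{conjecture}

We study its first consequence, that a central zero forces a nonzero Selmer class. Let $\K$ be a CM field with maximal totally real subfield $F$. Let $W$ be a skew-Hermitian space of dimension $n\geq1$ over $\K$, with signature $(r_\tau,r_{\bar\tau})$ at the embedding $\tau:\K\to\mathbb{C}$. The signature may vary with $\tau$. Let $\pi$ be a cuspidal automorphic representation of $\Un(W)$ in the holomorphic discrete series at infinity. We assume that its base change $\Pi$ is cuspidal or, more generally, an isobaric sum of distinct conjugate self-dual cuspidal representations. Let $\chi$ be a unitary Hecke character of $\K$ with $\chi|\cdot|^{n/2}$ algebraic. Given $\iota:\mathbb{C}\simeq\bar\Q_p$, let $M$ be the semisimple representation of $G_\K$ with
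$$L(M,z)=L(z+\tfrac12,\Pi\otimes\chi^{-1}).$$
Throughout we assume, as in \cite{Wan}, that the signature is the one for which the doubling method reaches the central value. With the cyclotomic character of Hodge--Tate weight $1$, this reads
\begin{itemize}
\item[(Crit)] For every $\tau$, exactly $r_\tau$ of the Hodge--Tate weights of $M$ at $\tau$ are positive.
\end{itemize}
The closest earlier result is the main theorem of \cite{Wan}.

\begin{theorem}[Wan]\label{thm:wan}
Let $p$ be odd and completely split in $\K$, let the group be $\Un(r,s)$, and let $\pi$ be unramified and ordinary above $p$. Assume that $M$ is residually absolutely irreducible, that neither $0$ nor $1$ is a Hodge--Tate weight of $M$, and that the group is quasi-split wherever a certain local $L$-factor has a pole. If $L(M^\vee(1),0)=0$, then the Selmer group of $M$ has positive rank.
\end{theorem}

We replace these hypotheses by two conditions at $p$. Here $\WD$ denotes the Weil--Deligne representation.
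\begin{itemize}
\item[(Spl)] $p$ is odd and unramified in $F$, and every prime of $F$ above $p$ splits in $\K$.
\item[(Ref)] For every $w|p$, the representation $M|_{G_w}$ is potentially crystalline, and its $(\varphi,\Gamma)$-module over the Robba ring has a saturated submodule $D_w^+$, of rank $r_w$, such that:

(a) the Hodge--Tate weights of $D_w^+$ are $\geq1$ and those of the quotient $D_w^-$ are $\leq0$;

(b) the character $\det\WD(D_w^+)$ occurs only once in $\bigwedge^{r_w}\WD(M|_{G_w})^{\mathrm{ss}}$.
\end{itemize}

\begin{theorem}\label{main}
Assume (Spl) and (Ref). If $L(M^\vee(1),0)=0$, then $H^1_f(\K,M)\neq0$.
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $L(M^\vee(1),0)=0$. Then $H^1_f(\K,M)\neq0$ in each of the following cases.
\begin{itemize}
\item[(i)] (Spl) holds, and each $M|_{G_w}$ with $w|p$ is potentially crystalline and satisfies the Panchishkin condition.
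\item[(ii)] $p$ is odd and completely split in $\K$, and for each $w|p$ the representation $\Pi_w$ is unramified and the $\binom{n}{r_\tau}$ products of $r_\tau$ of its Satake parameters are distinct. Here $\tau$ is the embedding inducing $w$.
\item[(iii)] $p$ splits completely in a certain number field and lies outside a certain set of density zero, both depending only on $(\pi,\chi)$.
\end{itemize}
\end{corollary}

Case (i) contains Theorem \ref{thm:wan}. Case (iii) shows that the theorem applies to every pair $(\pi,\chi)$ as above, whereas a general $\pi$ is not known to have any ordinary prime.

\begin{remark}
The weights $0$ and $1$ occur for elliptic curves. Let $E/F$ be a modular elliptic curve and $\xi$ any character of $G_\K$ of finite order with $L(E/\K,\xi,1)=0$. Case (ii) gives $H^1_f(\K,V_pE\otimes\xi)\neq0$ for every odd prime $p$ of good reduction which splits completely in $\K$, since $a_w^2\neq4p$.
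\end{remark}

\begin{remark}
The conclusion should hold for every $p$, and we do not prove this. Conditions (Spl) and (Ref) provide an ordinary locus and a finite slope vector in $\pi$, and they are used again in Lemma \ref{lem:refined}. Like Theorem \ref{thm:wan}, our result rests on the endoscopic classification for unitary groups. What we use of it is stated in Theorem \ref{thm:galois}; see the introduction of \cite{CZ} for its inputs.
\end{remark}

\noindent\underline{Comparison to Literature}\\
For $F=\Q$ and conjugate self-dual $M$ without the weights $0$ and $1$, results of this kind are due to Skinner--Urban \cite{SU06} and, for root number $-1$, to Bella\"iche--Chenevier \cite{BC}; see also \cite{Her}. They use finite slope deformations of classical forms. Over other fields, or without self-duality, units interfere with their construction. Wan's solution, which we adopt, is to work at a non-classical point of a Klingen Eisenstein family on $\Un(r+1,s+1)$ and to control the interfering classes by the main conjecture of Wiles. A non-ordinary variant on $\Un(3,1)$ is in \cite{CLW}. For elliptic curves over $\Q$, a converse theorem at every prime has been announced in \cite{OA} (see \cite{BT}); we use neither that result nor its method.\\

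\noindent\underline{Our Idea}\\
The hard step is to show that the Eisenstein family does not vanish at the non-classical point. In \cite{Wan} a differential operator carries it to a classical Eisenstein series, and this is the source of the conditions on the weights and on quasi-splitness. We proceed differently.
\begin{itemize}
\item As in the Rallis tower, we lift $\pi$ to $\Un(r+k,s+k)$ for all $k$, always with a $p$-adic Siegel Eisenstein series of weight $n$ as kernel. A Fourier--Jacobi coefficient of the kernel is a theta series of rank $k$ times an Eisenstein series of weight $n-k$. Such factorizations go back to B\"ocherer and Ikeda \cite{Ike}; see also \cite{Tak}. We let $k$ tend to infinity while converging $p$-adically. The resulting products then approximate every overconvergent cusp form, so some lift is nonzero.
\item The Galois representation of this lift is the sum of $M$ and $2k$ characters, and $k$ abelian Selmer groups now interfere. A determinant argument in a generalized matrix algebra bounds their effect by the product of their characteristic ideals. The same product divides the deepest constant term of the lift. This extends the lattice construction of \cite{SU14}.
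\item We work over a small disc in characteristic zero, with Coleman's construction of families \cite{Col,KL}. So residual representations and ordinarity play no role.
\end{itemize}

Section 2 fixes notation, and Section 3 treats finite slope families. Sections 4 and 5 construct the kernel. Section 6 computes the Hecke action and the constant terms of the lift and proves its non-vanishing. Section 7 produces the Selmer class.

\section{Set Up and Formulation}
Put $d=[F:\Q]$. Let $\eta$ be the character of $\K/F$ and $c\in G_F$ a complex conjugation. We identify $\mathbb{C}$ with $\bar\Q_p$ by $\iota$, and write $\tau|w$ if $\tau$ induces the place $w|p$. Uniformizers correspond to geometric Frobenius elements $\Fr$, so $|\cdot|$ corresponds to the cyclotomic character $\epsilon$. The coefficient field $L$ is a finite extension of $\Q_p$, enlarged when necessary.

Write $\chi_\infty(z)=\prod_\tau\tau(z)^{\kappa_\tau-n/2}$, with integers satisfying $\kappa_\tau+\kappa_{\bar\tau}=n$. Put
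$$\chi_F=\chi|_{\A_F^\times},\qquad\psi=\chi_F\eta^n,\qquad\chi_t=\chi|\cdot|_\K^{n/2+t}.$$
The character $\psi$ is totally even of finite order. Fix a finite set $\Sigma$ of finite places of $F$. It contains the places above $2p$, those where $\K/\Q$, $W$, $\pi$ or $\chi$ is ramified, and a split place $v_0\nmid p$. Let $\Sigma'$ be the set of places in $\Sigma$ prime to $p$. The letter $u$ denotes a place of $\K$ which is split over $F$ and not above $\Sigma$.

Let $V$ be a skew-Hermitian space of dimension $m\equiv n\pmod 2$. A point of its symmetric domain gives decompositions $V_\tau=V_\tau^+\oplus V_\tau^-$, with $V^+_{\bar\tau}$ dual to $V_\tau^-$. Put $m_\tau=\dim V_\tau^+$; for $V=W$ this is $r_\tau$. We have $\fp^+=\bigoplus_{\{\tau,\bar\tau\}}V^+_\tau\otimes V^+_{\bar\tau}$. A weight is a tuple of integers $\ua=(a_{\tau,1}\geq\dots\geq a_{\tau,m_\tau})_\tau$. Holomorphic forms of weight $\ua$ are killed by $\fp^-$ and have $K_\infty$-type $\bigotimes_\tau S^{a_\tau}(V^+_\tau)$, where $S^a$ has highest weight $a$. We write $\ua+t$ when $t$ is added to all entries, and $\uk$ for the weight with $a_{\tau,i}=\kappa_\tau$. Put
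\begin{equation}\label{eq:HT}
h_{\tau,i}=a_{\tau,i}-\kappa_\tau+m_\tau+1-i+\tfrac{n-m}{2}\qquad(1\leq i\leq m_\tau).
\end{equation}
We use the following known results.

\begin{theorem}\label{thm:galois}
Let $\sigma$ be a cuspidal representation of $\Un(V)$ in the holomorphic discrete series of weight $\ua$, unramified outside $\Sigma$. There is a semisimple representation $\rho_\sigma$ of $G_{\K,\Sigma}$, attached to $\mathrm{BC}(\sigma)\otimes\chi^{-1}|\cdot|^{1/2}$, with these properties.
\begin{itemize}
\item[(i)] $\rho_\sigma^c\simeq\rho_\sigma^\vee\otimes\psi^{-1}\epsilon$. On any irreducible constituent satisfying the same relation, the resulting pairing is symmetric.
\item[(ii)] $\rho_\sigma$ is de Rham, with Hodge--Tate weights $h_{\tau,i}$ and $1-h_{\bar\tau,i}$ at $\tau$.
\item[(iii)] At every finite place $w$ split over $F$, including $w|p$, the semisimplification of $\WD(\rho_\sigma|_{G_w})$ is that of the parameter of $\sigma_w\otimes\chi_w^{-1}|\cdot|^{1/2}$. The eigenvalues of $\Fr_u$ have complex absolute value between $q_u^{-m}$ and $q_u^m$.
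\item[(iv)] If the Arthur parameter of $\sigma$ is generic, then every cuspidal representation nearly equivalent to $\sigma$ is tempered, and $\rho_\sigma$ is pure of weight $-1$ at all finite places.
\end{itemize}
\end{theorem}

The base change is given by \cite{Mok} and \cite[Theorems 2.1 and 2.6]{CZ}. Its compatibility at all split places also holds for non-generic parameters. Indeed, in \cite[Section 4]{CZ} the parameter is read off from the stable range theta lift of $\sigma$ to a quasi-split group. The split components of that lift are given by \cite{Mok}, and they are induced from a twist of $\sigma_w^\vee$ and a character. For the Galois representations and temperedness see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}. The symmetry in (i) is \cite[Theorem 1.2]{BCsign}.

We have $M=\rho_\pi$. By (\ref{eq:HT}), condition (Crit) says that the weight of $\pi$ is $(\kappa_\tau+\mu_{\tau,i})$, where each $\mu_\tau$ is a partition with at most $r_\tau$ parts. Condition (Ref) gives $r_\tau=r_w$ for $\tau|w$. We may and do take $D^+_{\bar w}$ to be the orthogonal complement of $D_w^+$.

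\begin{lemma}\label{lem:noncusp}
Let $\ua$ be a discrete series weight. To a system of Hecke eigenvalues in the holomorphic forms of weight $\ua$, unramified outside $\Sigma$, there are attached an integer $j\geq0$ and a representation
$$\rho=\rho_\sigma\oplus\bigoplus_{i=1}^j\big(\xi_i\oplus\xi_i^{-c}\psi^{-1}\epsilon\big).$$
Here $\sigma$ is cuspidal on a unitary group in $m-2j$ variables, and $\xi_i$ is an algebraic Hecke character with Hodge--Tate weights $h_{\tau,m_\tau+1-i}$. The representation $\rho$ gives the supercuspidal support at split places as in Theorem \ref{thm:galois}(iii). If the system occurs in forms whose constant terms along all isotropic subspaces of dimension $k$ vanish, then $j<k$. If all $h_{\tau,i}$ are large, the Hecke operators at the places $u$ act semisimply and separate cusp forms from the rest.
\end{lemma}

\begin{proof}
Filter the forms by the largest dimension $j$ of an isotropic subspace along which some constant term is nonzero. The constant term embeds the $j$-th graded piece in a sum of representations induced, without normalization, from $(\xi\circ\det)\otimes\sigma$. Here $\sigma$ is cuspidal and holomorphic, and its weight is obtained by deleting the last $j$ entries of each $a_\tau$. The deleted entries are equal, and they give the infinity type of $\xi$. This is the usual description of the Siegel operator: the forms on $\GL_j$ that occur have finite-dimensional Archimedean component, so they are characters.

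We get $\rho$ with $\xi_i=\xi\chi^{-1}|\cdot|^{i-m/2}$. The Hecke action on each graded piece is semisimple. An algebraic character with weights $h_\tau$ has absolute value $q_u^{-(h_\tau+h_{\bar\tau})/2}$ at $\Fr_u$. So for large weights the eigenvalues determine $j$.
\end{proof}

\section{Finite Slope Theory for $\mathrm{U}(r,s)$}
\subsection{Notations and Conventions}\label{sec:geom}
Assume (Spl), and assume that $m_\tau=m_w$ depends only on the place $w$ with $\tau|w$. Fix a self-dual lattice in $V\otimes\Q_p$ and compatible decompositions $V_w=V_w^+\oplus V_w^-$, with $\dim V_w^+=m_w$ and $V_{\bar w}^\pm=(V_w^\pm)^\perp$. Let $P\subset\Un(V)(F_p)$ be the stabilizer of the $V_w^+$, and $N_P$ its unipotent radical. We use levels $K=K^pK_p$ with $K^p$ sufficiently small, and with $K_p$ a principal congruence subgroup or its product with $N_P(\Z_p)$.

The following geometry is standard; see \cite{Lan} for compactifications, \cite[Chapter 8]{Hida} for the ordinary locus, and \cite{Far,Bra} for canonical subgroups. Let $X_K$ be the minimal compactification of the locally symmetric variety of $\Un(V)$. It is a union of components of a compactified PEL Shimura variety. Holomorphic forms of weight $\ua$ are the sections of a coherent sheaf $\omega^{\ua}$ on $X_K$. The Hodge line bundle $\omega$ is ample, $\omega^{\ua+t}=\omega^{\ua}\otimes\omega^t$, and $\omega^{\uk}$ is invertible.

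At hyperspecial level at $p$, choose a lift $A\in H^0(\omega^b)$ of a power of the Hasse invariant, with $b$ sufficiently divisible. For small rational $\varepsilon\geq0$, let $X_K(\varepsilon)$ be the open and closed part of $\{|A|\geq p^{-\varepsilon}\}$ where the level structure maps $V^+$ to the canonical subgroup. It is affinoid, and $X_K(0)$ meets every component of $X_K$. By the maximum principle, a closed analytic subset of $X_K(\varepsilon)$ which misses $X_K(0)$ misses some $X_K(\varepsilon')$ with $\varepsilon'>0$.

Let $\Lambda$ be the ring of germs of rigid analytic functions of $t$ at $t=0$. It is a henselian discrete valuation ring. A \emph{classical point} is a positive multiple $t$ of $b$ which is sufficiently close to $0$ $p$-adically; in particular it is large. Define the $\Lambda$-module of families
$$\mathcal{M}(V,\ua)=\varinjlim_{K,\ \varepsilon>0,\ \mathbb{D}}A^{t/b}\cdot H^0(X_K(\varepsilon)\times\mathbb{D},\omega^{\ua}),$$
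where $\mathbb{D}$ runs over discs around $0$. At $t\in b\Z\cap\mathbb{D}$ a family specializes to an overconvergent form of weight $\ua+t$. Two choices of $A$ differ by a function close to $1$, so the definition does not depend on $A$. Families around another point $t_0\in b\Z$ are defined in the same way.

For $g\in\Un(V)(\A_f^p)\times P$ put $\nu(g)=\prod_{w|p}|\det(g|V_w^+)|_w$. On the canonical ordinary locus $\nu(g)^{-b}\,gA/A$ is congruent to $1$. So $\nu(g)^{-t}g$ acts on families. We always use this normalized action on families.

Let $Y\subset V$ be isotropic of dimension $k$, with $Y_w\subset V_w^+$ for all $w$. The constant term along $Y$ is the restriction to a boundary component, which is a Shimura variety for $Y^\perp/Y$, and it maps families to families. The torus of a degenerating ordinary abelian variety lies in its multiplicative part. Hence every point of $X_K(0)$ on a boundary stratum of this type is a translate under $\Un(V)(\A_f^p)\times P$ of a canonical ordinary point of this component.

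Let $\mathcal{M}^{(k)}(V,\ua)$ be the submodule defined by the coherent subsheaf of forms whose constant terms vanish on all strata attached to isotropic subspaces of dimension $k$. For $k=1$ these are the cusp forms. Below, $\mathcal{F}$ is $\omega^{\ua}$ or one of these subsheaves.

\begin{lemma}\label{lem:dense}
The sections $h/A^e$, with $e\geq0$ and $h\in H^0(X_K,\mathcal{F}\otimes\omega^{be})$, are dense in $H^0(X_K(\varepsilon),\mathcal{F})$.
\end{lemma}

\begin{proof}
The set $\{|A|\geq p^{-\varepsilon}\}$ is cut out of the affine variety $X_K[1/A]$ by the inequalities $|f_i/A|\leq p^\varepsilon$, where the $f_i$ generate $\omega^b$ integrally. So it is a Weierstrass domain, and algebraic sections are dense on it. The same then holds on an open and closed part.
\end{proof}

\subsection{Finite Slope Families}
Let $K$ be hyperspecial outside $\Sigma$, with $K_p\supset N_P(\Z_p)$. Let $\rho$ be attached to an eigenform of weight $\ua+t$. We normalize the Hecke operator $T_u$ so that its eigenvalue is the trace of $\Fr_u$ on $\rho\otimes\epsilon^{-t}$. In families, $\epsilon^t$ denotes the $t$-th power of the pro-$p$ part of $\epsilon$.

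For $w|p$ and $0\neq a\in\mathcal{O}_w$, let $z_w(a)\in P$ act by $a$ on $V_w^+$ and by $1$ on $V_w^-$. Put
\begin{equation}\label{eq:U}
U_w(a)=\chi_w(a)^{-m_w}|a|_w^{m_w(1-m_{\bar w})/2}\cdot\mathrm{Av}_{N_P(\Z_p)}\circ z_w(a).
\end{equation}
By Casselman's theory, the finite slope part of a smooth representation is its Jacquet module along $P$. So on classical forms a nonzero system of eigenvalues of the $U_w(a)$ is the determinant of a summand of dimension $m_w$ of $\WD(\rho\otimes\epsilon^{-t}|_{G_w})^{\mathrm{ss}}$.

The operator $U=\prod_wU_w(p)$ improves overconvergence, so it is compact. By \cite{Col}, the part of slope $\leq h$ of the families of level $K$ with values in $\mathcal{F}$ is a finite free direct summand over $\Lambda$. It is independent of $\varepsilon$ and commutes with specialization. A \emph{local summand} is its localization at a maximal ideal of the $\Lambda$-algebra generated by the $T_u$ and the $U_w(a)$.

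Write $\mathcal{R}(\delta)$ for the $(\varphi,\Gamma)$-module of rank one attached to a character $\delta$ of $\K_w^\times$, and $D(\rho)$ for the $(\varphi,\Gamma)$-module of $\rho|_{G_w}$.

\begin{proposition}\label{prop:family}
Let $\mathsf{M}$ be a local summand, and let $\TT\subset\mathrm{End}_\Lambda(\mathsf{M})$ be the $\Lambda$-algebra generated by the $T_u$.
\begin{itemize}
\item[(i)] At classical points, $\mathsf{M}$ specializes to classical sections of $\mathcal{F}\otimes\omega^t$.
\item[(ii)] $\TT$ is reduced. Over a small disc it carries a continuous pseudocharacter $\mathsf{T}$ of $G_{\K,\Sigma}$ with $\mathsf{T}(\Fr_u)=T_u$.
\item[(iii)] Take a system of eigenvalues of $\mathsf{M}$ at a classical point. Let $\rho_y=\rho\otimes\epsilon^{-t}$, let $\mathsf{u}_w(a)$ be the eigenvalue of $U_w(a)$, and put
$$\delta_w(a)=\mathsf{u}_w(a)\prod_{\tau|w}\tau(a)^{\sum_ih_{\tau,i}},$$
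with $h_{\tau,i}$ computed from $\ua$. Then $D(\rho_y)$ has a saturated submodule $D_y^+$ with weights $h_{\tau,i}$ and determinant $\mathcal{R}(\delta_w)$, and $\mathrm{Hom}(\mathcal{R}(\delta_w),\bigwedge^{m_w}D(\rho_y))$ is a line.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $e_t$ be the slope projector. By Lemma \ref{lem:dense} there are finitely many sections $h_i/A^e$ whose images under $e_0$ span the image of $e_0$. For $t$ near $0$ the forms $e_t(h_iA^{t/b-e})$ then span the image of $e_t$. If $t\geq be$, the forms $h_iA^{t/b-e}$ are classical. The projector $e_t$ is a limit of polynomials in $U$, so it preserves classical forms.

(ii) By (i) and Lemma \ref{lem:noncusp}, a nilpotent element of $\TT$ vanishes at all classical points, hence is zero. The pseudocharacter exists by \cite[Proposition 7.1.1]{Che}.

(iii) At each $\tau|w$, the filtration on $D_{\mathrm{pst}}(\rho_y)$ has the $m_w$ fixed jumps $-h_{\tau,i}$, and its other jumps are $2t+O(1)$. All Frobenius slopes are therefore bounded below. The valuation of $\mathsf{u}_w(p)$ is bounded, so the summand with determinant $\mathsf{u}_w$ has $m_w$ bounded slopes. Since the Newton polygon lies above the Hodge polygon, the other slopes tend to infinity with $t$. Thus this summand comes from the part of small slope of $D_{\mathrm{pst}}(\rho_y)$. That part is stable under Frobenius, monodromy and the Galois action, and $\mathsf{u}_w$ occurs once in the exterior power. By weak admissibility its filtration jumps are the bounded ones. Now apply Berger's equivalence \cite{Ber}.
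\end{proof}

\section{Eisenstein Series and Fourier--Jacobi Coefficients}
\subsection{Local Sections}
Let $\bG_N=\Un(N,N)$, and let $Q$ be the stabilizer of a Lagrangian $\mathbf{Y}$. Its elements are $n(x)m(a)$, with $x\in\mathrm{Her}_N$ and $a\in\GL(\mathbf{Y})$. At $p$ we take $V_w^+=\mathbf{Y}_w$. Let $I_N(t)=\bigotimes_vI_{N,v}(t)$ be the space of smooth functions with
$$f(n(x)m(a)g)=\chi_t(\det a)f(g).$$
The unitary axis is $\mathrm{Re}\,t=(N-n)/2$. Let $W_T(f_v)$ be the local Fourier coefficient of index $T$, that is, the Fourier transform at $T$ of $x\mapsto f_v(w_Nn(x))$, where $w_N=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

For $v\notin\Sigma$ let $f_v^\circ$ be the spherical section. For $v\in\Sigma'$ and a Schwartz function $\Phi$ on $\mathrm{Her}_N(F_v)$, let $f_\Phi$ be the section supported in the big cell with $W_T(f_\Phi)=\Phi(T)$. At $p$ we use Godement sections, as in \cite{EHLS,Wan}. We write $\one$ for the characteristic function of the integral matrices.

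\begin{lemma}\label{lem:psection}
Let $v|p$, and let $\Phi$ be a Schwartz function on $\mathrm{Her}_N(F_v)=\mathrm{M}_N(F_v)$. There is a unique section $f_\Phi\in I_{N,v}(t)$, holomorphic for $n+2\,\mathrm{Re}\,t>N-1$, such that for invertible $T$
$$W_T(f_\Phi)=\chi_F(\det T)|\det T|_v^{n+2t-N}\Phi(T).$$
Translation by $n(x)$ multiplies $\Phi$ by the additive character attached to $x$, and $m(a)f_\Phi=\chi_t(\det a)f_{\Phi(a^*\cdot a)}$. The restriction of $f_\Phi$ to $\bG_{N-1}$ is
$$c_0\,\gamma_v(n+2t-N+1,\chi_F)^{-1}f_{\Phi'},\qquad\Phi'(T)=\Phi(\mathrm{diag}(T,0)),$$
where $\gamma_v$ is Tate's factor and $c_0\neq0$ is a constant.
\end{lemma}

\begin{proof}
Let $w|v$. Let $\hat\Psi$ be the characteristic function of a small compact open subgroup of $\GL_N(F_v)$, divided by its volume. Put
$$f_\Phi(g)=\chi_{t,w}(\det g)\int_{\GL_N(F_v)}(\Phi\otimes\Psi)((0,y)g)\,\chi_F(\det y)|\det y|^{n+2t}\,d^\times y.$$
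Its coefficient is $\int\Phi(y)\hat\Psi(Ty^{-1})\chi_F(\det y)|\det y|^{n+2t-N}d^\times y$, as required. For large $\mathrm{Re}\,t$ a section is determined by these coefficients. This gives uniqueness and the transformation laws.

By the Godement--Jacquet functional equation, $f_\one(1)$ is a nonzero constant times $\prod_{j=0}^{N-1}\gamma_v(n+2t-j,\chi_F)^{-1}$. The section $f_\one$ is an eigenvector of $\mathrm{Av}_{N_P(\Z_p)}\circ z_w(p)$ with eigenvalue $\chi_{t,w}(p)^N$. Its restriction is an eigenvector of the corresponding operator on $\bG_{N-1}$ with eigenvalue $\chi_{t,w}(p)^{N-1}$. For large $t$ the pieces of the Bruhat filtration of the Jacquet module have distinct central exponents, and the piece with this eigenvalue is a line. So the restriction is a multiple of $f_\one$ for $\bG_{N-1}$, and evaluation at $1$ gives the multiple. Every $\Phi$ is a combination of dilates of $\one$ multiplied by characters, so the general case follows.
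\end{proof}

\subsection{The Siegel Eisenstein Family}
Let $\mathcal{I}_N$ be the tensor product of three factors: the $\Lambda$-module generated by the translates of $f^\circ=\bigotimes_{v\notin\Sigma}f_v^\circ$; the modules of all $\Lambda$-valued sections at the places of $\Sigma'$; and the span of the $f_\Phi$ at $p$. It carries the normalized action of $\bG_N(\A_f^p)\times Q(F_p)$. At a classical point we complete $f\in\mathcal{I}_N$ by the Archimedean section of weight $\uk+t$. This gives an absolutely convergent holomorphic Eisenstein series $E(f,t)$. We view it as a section of $\omega^{\uk+t}$ in such a way that its Fourier expansion is its algebraic $q$-expansion. Put
$$C_N(t)=c_N\prod_{j=0}^{N-1}\Big(\frac{\Gamma(n+2t-j)}{(2\pi i)^{n+2t-j}}\Big)^dL^\Sigma(n+2t-j,\chi_F\eta^j).$$
For a suitable constant $c_N\neq0$, and a pure tensor $f$ which is spherical outside $\Sigma$, the coefficient of $C_N(t)E(f,t)$ at $T>0$ is
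\begin{equation}\label{eq:fourier}
\mathrm{N}_{F/\Q}(\det T)^{n+2t-N}\prod_{v\in\Sigma}W_T(f_v)\prod_{v\notin\Sigma}F_v\big(T,\chi_F(\varpi_v)q_v^{-n-2t}\big).
\end{equation}
Here $F_v(T,X)$ is the polynomial part of the Siegel series. It is zero unless $T$ is integral, and it is $1$ for almost all $v$. The other nondegenerate coefficients vanish. See \cite[Sections 18--19]{Shi} and \cite[Lemmas 11.4 and 11.7]{SU14}. The Archimedean computation only needs $n+2t\geq N$.

By \cite{DR} there are meromorphic germs $\mathcal{L}_j$ whose values at classical points are
\begin{equation}\label{eq:Lj}
\mathcal{L}_j(t)=L^{(p)}(j-2t,\psi^{-1}\eta^{j-1})\prod_{v\in\Sigma'}L_v(1-j+2t,\psi\eta^{j-1})^{-1}.
\end{equation}
The first factor can have a pole at $t=0$ only if $j=1$ and $\psi=1$. That pole is at most simple, and the factor at $v_0$ cancels it. So $\mathcal{L}_j$ is a nonzero element of $\Lambda$.

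\begin{proposition}\label{prop:siegel}
There is an equivariant $\Lambda$-linear map $\mathcal{E}_N$ from $\mathcal{I}_N$ to the families of weight $\uk$ on $\bG_N$, with $\mathcal{E}_N(f)_t=C_N(t)E(f,t)$ at classical points. The constant term of $\mathcal{E}_N(f)$ along the standard line in $\mathbf{Y}$ lies in $\mathcal{L}_{N-n}\cdot\mathcal{E}_{N-1}(\mathcal{I}_{N-1})$. For $N\leq n$ the same holds around any positive $t_0\in b\Z$.
\end{proposition}

\begin{proof}
At a classical point the constant term of $E(f,t)$ is the Eisenstein series of $f|_{\bG_{N-1}}$. By Lemma \ref{lem:psection}, the constant term of $C_NE(f)$ is
$$\frac{C_N(t)}{C_{N-1}(t)}\prod_{v|p}\gamma_v(n+2t-N+1,\chi_F)^{-1}\cdot C_{N-1}(t)E(f',t)$$
for some $f'\in\mathcal{I}_{N-1}$. By the functional equation of $L(z,\chi_F\eta^{N-1})$, the scalar in front is $\mathcal{L}_{N-n}(t)$ times a nonzero constant and the $\epsilon$-factors at $\Sigma'$. The latter are units of $\Lambda$.

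Next, each Fourier coefficient of $C_NE(f)$ is interpolated by an element of $\Lambda$. For $T>0$ this follows from (\ref{eq:fourier}) and the Iwasawa decomposition outside $\Sigma$. Indeed $\mathrm{N}_{F/\Q}(\det T)\prod_{v|p}|\det T|_v$ is a $p$-adic unit, and for $v\in\Sigma'$ the integral $W_T(f_v)$ may be taken over a compact set independent of $t$. A degenerate $T$ is moved to the form $\mathrm{diag}(T_0,0)$ by a rational $m(a)$, at the cost of a unit of $\Lambda$, and we use induction on $N$. As $\mathcal{I}_N$ is stable under translation, the same holds at every cusp $m(a)$ with $a\in\GL_N(\A_{\K,f})$.

It suffices to construct $\mathcal{E}_N(f)$ when $f$ is spherical outside $\Sigma$ and $\Phi=\one$ at $p$. Then $E(f,t)$ is an eigenform of $U$ with a nonzero eigenvalue independent of $t$. So it lies in the specialization of a finite free module $\mathsf{N}$ of families of bounded slope. By the $q$-expansion principle on the Igusa tower \cite[Section 8.4]{Hida}, the Fourier coefficients at the above cusps have no common kernel on $\mathsf{N}/t\mathsf{N}$. Hence finitely many of them form a basis of $\mathsf{N}^\vee$. Define $\mathcal{E}_N(f)\in\mathsf{N}$ by these coefficients. Equivariance can be checked at classical points. The argument around $t_0$ is the same.
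\end{proof}

\begin{proposition}\label{prop:center}
For $f\in\mathcal{I}_n$, the form $\mathcal{E}_n(f)_0$ is classical. It equals $C_n(0)E(f,0)$, where $E(f,0)$ is defined by analytic continuation with Archimedean type $\uk$.
\end{proposition}

\begin{proof}
The point $t=0$ lies on the unitary axis, so the Eisenstein series is regular there. So is $C_n$, since $\psi\eta\neq1$. Formula (\ref{eq:fourier}) holds at $t=0$. Thus the two forms have the same nondegenerate Fourier coefficients at the cusps $m(a)$, and those of $\fp^-E(f,0)$ vanish.

Fix $f$ away from $v_0$. Choose a Schwartz function on the unipotent radical of $Q(F_{v_0})$ whose Fourier transform is nonzero and supported on invertible matrices. Convolution with it kills all degenerate coefficients, and it is a nonzero operator on $I_{n,v_0}(0)$. So the map $f_{v_0}\mapsto\fp^-E(f,0)$ has a nonzero kernel. It is $\bG_n(F_{v_0})$-equivariant, and $I_{n,v_0}(0)$ is irreducible because $v_0$ splits. Hence $E(f,0)$ is holomorphic. The same argument now applies to $f_{v_0}\mapsto\mathcal{E}_n(f)_0-C_n(0)E(f,0)$, by the $q$-expansion principle.
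\end{proof}

\subsection{Fourier--Jacobi Coefficients}
Let $k=2l$ with $l\in b\Z$ positive, and let $Y\subset\mathbf{Y}$ be spanned by the first $k$ basis vectors for $\bG_{n+k}$. The center of the unipotent radical of its stabilizer is $\mathrm{Her}_k$. We consider the Fourier--Jacobi coefficient of index $1_k$.

A Schwartz function $\phi$ on $\mathrm{M}_{k\times n}(\A_{\K,f})$, together with the Gaussian at infinity, defines a Jacobi theta series $\Theta_\phi$. We use the Weil representation of $\Un(k)\times\bG_n$ with trivial splitting characters, where $\Un(k)$ is the definite group of $1_k$. So $\Theta_\phi$ has weight $\omega^l$. Call $\phi$ \emph{admissible} if outside $\Sigma$ it is the translate of the standard vector by some $h\in\Un(k)(\A_f^\Sigma)\subset\GL(Y)(\A_f^\Sigma)$.

Let $\mathcal{J}$ be the span of the $\bG_n(F_{\Sigma'})$-translates of the sections $f^\circ\otimes\bigotimes_{v\in\Sigma}f_{\Phi'_v}$ on $\bG_n$, where $\Phi'_v$ is supported on invertible matrices for $v\in\Sigma'$. These sections define families around every positive $t_0\in b\Z$.

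\begin{lemma}\label{lem:FJ}
Let $f'\in\mathcal{J}$, and let $\phi$ be admissible, with $h$ as above. There is an $f\in\mathcal{I}_{n+k}$, spherical outside $\Sigma$, such that at classical points the coefficient of index $1_k$ of $\mathcal{E}_{n+k}(hf)_t$ is $\Theta_\phi\cdot C_n(t-l)E(f',t-l)$.
\end{lemma}

\begin{proof}
By linearity and $\bG_n(F_{\Sigma'})$-equivariance, we may assume that $\phi$ is a pure tensor and that $f'$ is one of the sections before translation. Write $T=\left(\begin{smallmatrix}1_k&R\\R^*&T_0\end{smallmatrix}\right)$ and $T'=T_0-R^*R$. For $v\in\Sigma$ choose $\Phi_v$ with $\Phi_v(T)=\phi_v(R)\Phi'_v(T')$ for all such $T$, and supported on invertible matrices if $v\in\Sigma'$. Take $f=f^\circ\otimes\bigotimes f_{\Phi_v}$. The degenerate coefficients vanish on both sides.

We have $\det T=\det T'$, and the exponent $n+2t-N$ is the same for $(t,n+k)$ and $(t-l,n)$. For $v\notin\Sigma$ and integral $R$ we have $F_v(T,X)=F_v(T',q_v^kX)$. This follows from the identity of local densities $\alpha(1_e,1_k\oplus T')=\alpha(1_e,1_k)\,\alpha(1_{e-k},T')$, valid for all large $e$. Translation by $h$ replaces $R$ by $h^*R$, keeps $T'$, and contributes a constant, which we absorb in $f$. So (\ref{eq:fourier}) gives the identity coefficient by coefficient. The same computation applies at every cusp $m(a)$ of $\bG_n$, since $\chi_t=\chi_{t-l}|\cdot|^l$.
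\end{proof}

\section{Differential Operators}
Let $W'$ be $W$ with the opposite form. For $k\geq0$ let $W_k=Y\oplus W\oplus Y^*$, where $Y$ is isotropic with basis $y_1,\dots,y_k$. Put $G_k=\Un(W_k)$ and $G'=\Un(W')$. The Lagrangian $Y\oplus W^\Delta$ of $W_k\oplus W'$ gives an embedding
$$G_k\times G'\hookrightarrow\bG_{n+k}.$$
At $p$ we take $W_{k,w}^+=Y_w\oplus W_w^+$ and $W_w'^+=W_w^-$. The sum of these decompositions differs from the one in Section 4 by an element of $\bG_n(F_p)$. We translate all forms by that element and omit it from the notation. The map of Shimura varieties is then given by the product of abelian varieties. It respects $\omega$, Hasse invariants and canonical subgroups. Define weights for $G_k$ and $G'$ by
$$\ua_k=(\kappa_\tau+\mu_{\tau,i})_{i\leq r_\tau+k},\qquad\ua'=(\kappa_\tau+\mu_{\bar\tau,i})_{i\leq r_{\bar\tau}},$$
where partitions are extended by zeros.

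We work at one Archimedean place $\{\tau,\bar\tau\}$, and take tensor products in general. The space $\fp^+$ of $\bG_{n+k}$ is the sum of four blocks
\begin{equation}\label{eq:blocks}
X_1=W_{k,\tau}^+\otimes W_{k,\bar\tau}^+,\quad X_2=W_{k,\tau}^+\otimes W'^+_{\bar\tau},\quad X_3=W'^+_\tau\otimes W_{k,\bar\tau}^+,\quad X_4=W'^+_\tau\otimes W'^+_{\bar\tau}.
\end{equation}
The block $X_1$ belongs to $G_k$, and $X_4=\fp'^+$ belongs to $G'$. By Cauchy's formula, $\mathrm{Sym}(X_2\oplus X_3)$ contains exactly once the space
$$\mathcal{P}=\big(S^{\mu_\tau}W_{k,\tau}^+\otimes S^{\mu_{\bar\tau}}W_{k,\bar\tau}^+\big)\otimes\big(S^{\mu_{\bar\tau}}W'^+_\tau\otimes S^{\mu_\tau}W'^+_{\bar\tau}\big).$$

\begin{proposition}\label{prop:diff}
For integers $t\geq0$ there is a $G_k\times G'$-equivariant holomorphic differential operator $\mathcal{D}_k$, from forms of weight $\uk+t$ on $\bG_{n+k}$ to forms of weight $(\ua_k+t,\ua'+t)$ on $G_k\times G'$, whose symbol is $\mathcal{P}$ modulo $X_4$. These operators extend to families around $t=0$.
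\end{proposition}

\begin{proof}
Let $\mathcal{N}=\mathrm{Sym}(\fp^+)$ be the generalized Verma module of lowest weight $\uk+t$. It is free over $\mathrm{Sym}(X_4)$. As a module for $\mathrm{Lie}\,G'$ it is therefore filtered by generalized Verma modules, whose lowest weights are $\uk+t$ plus partitions. Since $n+2t\geq n$, these are holomorphic discrete series. They are irreducible, they have no self-extensions in this category, and distinct ones have distinct infinitesimal characters. So $\mathcal{N}$ is their direct sum, and
$$\mathcal{N}^{\fp'^-}\simeq\mathcal{N}/X_4\mathcal{N}=\mathrm{Sym}(X_1\oplus X_2\oplus X_3).$$
Lift $\mathcal{P}$ through this isomorphism. The lift is also killed by the $\fp^-$ of $G_k$, because its $K'_\infty$-type does not occur in lower degree on the right. So it defines a homogeneous differential operator on the compact duals, and hence $\mathcal{D}_k$. The lift is the solution of a linear system which depends polynomially on $t$ and has a unique solution for all integers $t\geq0$. It is therefore a rational function of $t$, regular at $0$.

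The operator preserves holomorphy at the boundary, so it is an algebraic differential operator between coherent sheaves on the minimal compactifications, by GAGA; compare \cite{Har}. By the Leibniz rule, $A^{-t/b}\mathcal{D}_kA^{t/b}$ is a finite sum $\sum c_i(t)\mathcal{D}^{(i)}$, with linearly independent rational functions $c_i$ regular at $0$. Each $\mathcal{D}^{(i)}$ is a linear combination of specializations at positive multiples of $b$, so it is algebraic where $A\neq0$. Hence the sum acts on families.
\end{proof}

We use a chart adapted to $Y$. Write a point of the domain of $\bG_{n+k}$ as the graph of a map
$$Y_\tau^*\oplus W_\tau^-\oplus W'^-_\tau\longrightarrow Y_\tau\oplus W_\tau^+\oplus W'^+_\tau.$$
This is possible because the target is positive semidefinite. Let $\mathsf{z}$ be the block $Y^*\to Y$. Let $\zeta_0$ be the two blocks linking $Y,Y^*$ with $W$, and $\zeta'$ the two linking them with $W'$. The remaining block $x$ is a point of the domain of $\bG_n$. The domain of $G_k\times G'$ is given by $\zeta'=0$ and $x=\mathrm{diag}(x_0,x')$. This chart is a $G_k(\mathbb{C})$-translate of the Harish-Chandra chart. So in it $\mathcal{D}_k$ is the constant coefficient operator given by the lift of $\mathcal{P}$, with $Y_\tau\oplus W_\tau^+$ in place of $W^+_{k,\tau}$.

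The Weil representation for $W\oplus W'$ is the tensor product of those for $W$ and $W'$, compatibly with theta distributions and Gaussians. So for $x=\mathrm{diag}(x_0,x')$ we have
$$\Theta_{\phi_0\otimes\phi'}=e(\mathrm{tr}\,\mathsf{z})\,\Theta_{\phi_0}(\zeta_0,x_0)\,\Theta_{\phi'}(\zeta',x').$$
Suppose $k\geq n$. In the first factor of $\mathcal{P}$ choose the extremal vector $\mathsf{e}$ which has weight $\mu_\tau$ on $y_1,\dots,y_{r_\tau}$ at $\tau$, and weight $\mu_{\bar\tau}$ on $y_{r_\tau+1},\dots,y_n$ at $\bar\tau$. The $\mathsf{e}$-component of $\mathcal{P}$ consists of polynomials in $\partial/\partial\zeta'$. They are pluriharmonic, because the two sets of indices are disjoint. Applying them to $\Theta_{\phi'}$ at $\zeta'=0$ gives a holomorphic theta series $\vartheta_{\phi'}$ on $G'$, of weight $\ua'-\uk+l$.

\begin{lemma}\label{lem:DFJ}
Let $E$ be a holomorphic form of weight $\uk+t$ on $\bG_{n+k}$.
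\begin{itemize}
\item[(i)] The constant term of $\mathcal{D}_kE$ along $Y$ is $\mathcal{D}_0$ applied to that of $E$.
\item[(ii)] Suppose that the coefficient of index $1_k$ of $E$ is $\Theta_{\phi_0\otimes\phi'}\cdot E'(x)$. Then that of the $\mathsf{e}$-component of $\mathcal{D}_kE$ is
$$e(\mathrm{tr}\,\mathsf{z})\,\Theta_{\phi_0}(\zeta_0,x_0)\,\vartheta_{\phi'}(x')\,E'(x_0,x').$$
\end{itemize}
\end{lemma}

\begin{proof}
Both coefficients are taken along $\mathrm{Her}_k\subset G_k$, so they commute with $\mathcal{D}_k$. The constant term of $E$ depends only on $x$. Consider weights under the diagonal torus of $G_k(\mathbb{C})$. A weight vector in the lift of $\mathcal{P}$ either involves $Y$ in every monomial, or does not involve $Y$ at all. In the second case it is the lift for $k=0$, by uniqueness. This gives (i).

By the same consideration, every monomial in the lift has equal degrees in $X_1$ and $X_4$. In the $\mathsf{e}$-component, a variable from $X_1$ must be $\partial/\partial\mathsf{z}_{ij}$ with $i\leq r_\tau<j$. It kills $e(\mathrm{tr}\,\mathsf{z})$. So only the terms of $\mathcal{P}$ itself contribute, which gives (ii).
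\end{proof}

\section{Global Computations and Non-vanishing}
\subsection{Hecke Projector}
The representation $\pi'=\bar\pi\otimes(\chi\circ\det)$ of $G'$ is holomorphic of weight $\ua'$, and $\rho_{\pi'}=M^c$. Above $p$ it is tempered without monodromy, so it is irreducibly induced from supercuspidal representations. Its Jacquet module therefore has the constituent attached to $D_w^\pm$. So $\pi'$ contains a holomorphic form $\varphi\neq0$, of a level $K'$ hyperspecial outside $\Sigma$, with
$$U'_{\bar w}(a)\varphi=\det\WD(D_w^+)(a)\,\varphi\qquad\text{for all }w|p.$$
Primes denote operators on $G'$, and we identify $\K_w$ with $\K_{\bar w}$. Let $\mathsf{M}'$ be the local summand whose fibre at $t=0$ contains $\varphi$. Let
$$\pr:\mathcal{M}(W',\ua')\to\mathsf{M}'$$
be averaging to level $K'$ followed by the projection. Since $U'$ is invertible on $\mathsf{M}'$, the map $\pr$ is invariant under $N_{P'}$. It carries $z_{\bar w}(a)$ to $U'_{\bar w}(a)$, up to the scalar in (\ref{eq:U}).

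\begin{definition}
For $f\in\mathcal{I}_{n+k}$ put
$\mathbf{F}_k(f)=(1\otimes\pr)\,\mathcal{D}_k\mathcal{E}_{n+k}(f)\in\mathcal{M}(W_k,\ua_k)\otimes_\Lambda\mathsf{M}'$.
\end{definition}

Define characters of $G_\K$ by
$$\alpha_i=\epsilon^{-i}\quad(0\leq i<k),\qquad\beta_j=\psi^{-1}\epsilon^{j-2t}\quad(1\leq j\leq k).$$
At $p$, divide the argument of $\Phi$ into blocks $T_1,\dots,T_4$ dual to those in (\ref{eq:blocks}). Call a pure tensor $f$ \emph{special} if it is spherical outside $\Sigma$ and $\Phi=\one(T_1)\Phi_0(T_2,T_3)\one(T_4)$ for some $\Phi_0$.

\begin{proposition}\label{prop:hecke}
If $\mathbf{F}_k(f)\not\equiv0\pmod t$ for some $f$ spherical outside $\Sigma$, then this holds for some special $f$. For special $f$, the element $\mathbf{F}=\mathbf{F}_k(f)$ satisfies
$$T_u\mathbf{F}=\Big(T'_{\bar u}+\sum_i\alpha_i(\Fr_u)+\sum_j\beta_j(\Fr_u)\Big)\mathbf{F},\qquad U_w(a)\mathbf{F}=|a|_w^{-k(k-1)/2}\,U'_{\bar w}(a)\mathbf{F}.$$
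\end{proposition}

\begin{proof}
Since $\pr$ is $N_{P'}$-invariant, $\mathbf{F}_k(f)$ depends only on the restriction of $\Phi$ to $T_4=0$. Any such restriction is a combination of translates of special ones under $P\subset G_k(F_p)$. This proves the first claim.

The orbit of the Lagrangian $Y\oplus W^\Delta$ under $G_k\times G'$ is open and dense. Its stabilizer consists of the pairs $(g,g')$ such that $g$ preserves $Y$ and induces $g'$ on $W$. Restriction to this orbit embeds $I_{n+k,v}(t)$ in the representation of $G_k(F_v)$ induced from $(\chi_t\circ\det_Y)\otimes C^\infty(G_0(F_v))$. On the last factor, the Bernstein centers of $G_0$ and $G'$ correspond under $\sigma\mapsto\sigma^\vee\otimes(\chi\circ\det)$, which corresponds to $\rho\mapsto\rho^c$. In normalized induction the character of $\GL(Y)$ is $\chi|\cdot|^{t-k/2}$. After twisting by $\chi^{-1}|\cdot|^{1/2-t}$ it contributes the $\alpha_i$, and its conjugate dual contributes the $\beta_j$. This proves the formula for $T_u$.

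By Lemma \ref{lem:psection}, the operator $\mathrm{Av}\circ z_w(a)$ of $G_k$ replaces $\Phi_0$ by $\chi_{0,w}(a)^{r_w+k}\Phi_0(aT_2,T_3)$, where $\chi_0=\chi|\cdot|^{n/2}$. The operator $\mathrm{Av}\circ z_{\bar w}(a)$ of $G'$ replaces it by $\chi_{0,\bar w}(a)^{r_w}\Phi_0(aT_2,T_3)$. With the scalars in (\ref{eq:U}) the characters $\chi$ cancel. Writing $r=r_w$, the remaining power of $|a|$ is
$$\tfrac12\big(nk+(r+k)(1-n+r-k)-r(1-n+r)\big)=-\tfrac12k(k-1).\qedhere$$
\end{proof}

\subsection{Constant Terms}
Put $\delta_j=\mathrm{ord}_{t=0}\mathcal{L}_j$ and $\delta=\delta_1+\dots+\delta_k$.

\begin{proposition}\label{prop:constant}
Suppose $L(M^\vee(1),0)=0$ and $k\geq1$. Then for every $f\in\mathcal{I}_{n+k}$, the element $\mathbf{F}_k(f)$ is congruent modulo $t^{\delta+1}$ to an element of $\mathcal{M}^{(k)}(W_k,\ua_k)\otimes\mathsf{M}'$.
\end{proposition}

\begin{proof}
We first show that $\mathbf{F}_0(f')\equiv0\pmod t$ for all $f'\in\mathcal{I}_n$. By Proposition \ref{prop:center}, the form $\mathcal{D}_0\mathcal{E}_n(f')_0$ is classical. In weight $\ua'$ all $h_{\tau,i}$ are $\geq1$, so the characters $\xi_i$ of Lemma \ref{lem:noncusp} are not of weight $-1$. Hence the generalized eigenspace of $\pi'$ in the classical forms consists of cusp forms, and they generate tempered representations.

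By the doubling method \cite{GPSR}, the integral over $G'$ of a Siegel Eisenstein series against the conjugate of such a cusp form is a sum of terms
$$\frac{L^S(t+\frac12,\Pi^\vee\otimes\chi)}{\prod_{j=0}^{n-1}L^S(n+2t-j,\chi_F\eta^j)}\prod_{v\in S}Z_v(t),$$
for a finite set $S$ of places. By temperedness the local zeta integrals $Z_v$ converge at $t=0$ \cite[Lemma 7.2]{Yam}. The denominator is nonzero there, and the numerator vanishes. So $\mathbf{F}_0(f')$ vanishes at $t=0$.

By Proposition \ref{prop:siegel} and Lemma \ref{lem:DFJ}(i), the constant term of $\mathbf{F}_k(f)$ along $Y$ is $\mathcal{L}_1\cdots\mathcal{L}_k\,\mathbf{F}_0(f')$ for some $f'$. It is therefore divisible by $t^{\delta+1}$. The same holds for all translates under $G_k(\A_f^p)\times P$. By Section \ref{sec:geom}, the first $\delta+1$ Taylor coefficients in $t$ of $A^{-t/b}\mathbf{F}_k(f)$ lie in the subsheaf defining $\mathcal{M}^{(k)}$ over $X_K(0)$, hence over some $X_K(\varepsilon)$ with $\varepsilon>0$.
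\end{proof}

\subsection{Non-vanishing}
Fix $t_0\in b\Z$ so large that the Eisenstein series on $\bG_n$ converge at $t_0$ and $I_{n,v}(t_0)$ is irreducible for $v\in\Sigma'$. Fix a canonical ordinary point $x_0$ of the open Shimura variety of $G_0$ at infinite level. For $f'\in\mathcal{J}$ put
$$H(f')=\mathcal{E}_n(f')(x_0,\cdot),$$
using $A$ to trivialize $\omega^t$ at $x_0$. This is a family around $t_0$ of forms of weight $\uk+t$ on $G'$, spherical outside $\Sigma$. Write $X'_K$ for the varieties attached to $G'$.

\begin{lemma}\label{lem:basepoint}
There are finitely many $f'_i\in\mathcal{J}$, a level $K_1\subset K'$ hyperspecial outside $\Sigma$, and $\varepsilon>0$, such that the $H(f'_i)_{t_0}$ have no common zero on $X'_{K_1}(\varepsilon)$.
\end{lemma}

\begin{proof}
By irreducibility, $\mathcal{J}$ gives all sections at $\Sigma'$ when $t=t_0$. Consider $E(f',t_0)(g)=\sum_\gamma f'(\gamma g)$ at a given $g$. The sections outside $\Sigma$, including the Archimedean ones, vanish nowhere. By weak approximation there is a $\gamma_0$ with $f'_p(\gamma_0g_p)\neq0$. Let the support of $f'_{\Sigma'}$ shrink to the coset of $\gamma_0g_{\Sigma'}$. By dominated convergence the sum tends to its nonzero term at $\gamma_0$. At a canonical ordinary boundary point the value is an Eisenstein series on a smaller group, and the same argument applies by Lemma \ref{lem:psection}.

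So at every canonical ordinary point at infinite level, some $H(f')_{t_0}$ is nonzero. Consider the finite-dimensional spaces of these forms which are stable under $K'^p\times(K'_p\cap P')$. Their zero loci descend to a filtered family of closed analytic subsets of $X'_{K'}(0)$ with empty intersection. By Noetherianity one of them is empty. Now take $\varepsilon$ small.
\end{proof}

\begin{lemma}\label{lem:basis}
For large $l$, every cusp form on $G'$ of weight $\ua'-\uk+l$ which is spherical outside $\Sigma$ is a linear combination of theta series $\vartheta_{\phi'}$ with $\phi'$ admissible.
\end{lemma}

\begin{proof}
The span of these theta series is stable under $G'(F_\Sigma)$. By the commutation relation for spherical Hecke algebras it is also stable under the Hecke operators outside $\Sigma$. By Lemma \ref{lem:noncusp} it is then stable under the cuspidal projection. So it suffices to show that no irreducible cuspidal representation of this weight, unramified outside $\Sigma$, is orthogonal to it.

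For large $k=2l$, the Rallis inner product formula \cite{Li92} expresses the norm of its theta lift to $\Un(k)$ as an absolutely convergent product of local integrals of matrix coefficients. Outside $\Sigma$ these are nonzero ratios of $L$-factors. At $\Sigma$ they can be made nonzero, because the dual pair is in the stable range \cite{Li89}. At infinity they are nonzero, because our pluriharmonic polynomials generate the holomorphic discrete series of this weight \cite{KV}. So the lift is nonzero. By real approximation on $\Un(k)$ it is nonzero at a point of $\Un(k)(\A_f)$, and this gives the required $\vartheta_{\phi'}$.
\end{proof}

\begin{proposition}\label{prop:nonzero}
There are $k\geq1$ and a special $f\in\mathcal{I}_{n+k}$ with $\mathbf{F}_k(f)\not\equiv0\pmod t$.
\end{proposition}

\begin{proof}
Put $H_i=H(f'_i)$, and let $\pr_0$ be the specialization of $\pr$ at $t=0$. It is continuous on forms over $X'_{K_1}(\varepsilon)$, and $\pr_0\varphi=\varphi\neq0$. Since $X'_{K_1}(\varepsilon)$ is affinoid, Lemma \ref{lem:basepoint} gives $\varphi=\sum_iH_{i,t_0}\varphi_i$, with overconvergent cusp forms $\varphi_i$ of weight $\ua'-\uk-t_0$. By Lemma \ref{lem:dense} there are an index $i$, an integer $e$ and a classical cusp form $\varphi_0$ with
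$$\pr_0\big(H_{i,t_0}\,\varphi_0A^{-e}\big)\neq0.$$
Now let $l\in b\Z$ tend to $+\infty$ in $\mathbb{R}$ and to $-t_0$ in $\Z_p$. The form $\varphi_l=\varphi_0A^{(l+t_0)/b-e}$ is a classical cusp form of weight $\ua'-\uk+l$. Since $H_i$ is a family around $t_0$,
$$H_{i,-l}\,\varphi_l=\big(H_{i,-l}A^{(l+t_0)/b}\big)\varphi_0A^{-e}\longrightarrow H_{i,t_0}\,\varphi_0A^{-e}.$$
So $\pr_0(H_{i,-l}\varphi_l)\neq0$ for some large $l$. Fix this $l$ and put $k=2l$. By Lemma \ref{lem:basis} there is an admissible $\phi'$ with
\begin{equation}\label{eq:nonzero}
\pr_0\big(\vartheta_{\phi'}\,H_{i,-l}\big)\neq0.
\end{equation}
Choose $\phi_0$ and $\zeta_0$ such that $\phi_0\otimes\phi'$ is admissible and $\Theta_{\phi_0}(\zeta_0,x_0)\neq0$. Take $f$ and $h$ from Lemma \ref{lem:FJ}, applied to $f'_i$ and $\phi_0\otimes\phi'$.

Let $\ell$ be the linear form which sends a form on $G_k$ to the coefficient of $e(\mathrm{tr}\,\mathsf{z})$ in its $\mathsf{e}$-component, evaluated at $(\zeta_0,x_0)$. We check that $\ell$ extends to families. Let $y$ be the canonical ordinary boundary point given by $Y$ and $x_0$. Then $\ell$ is defined on the stalk at $y$. It kills the multiples of a fixed power of the maximal ideal $\fm_y$. Indeed the constant term of an element of $\fm_y$ vanishes at $x_0$, and the nonzero Fourier--Jacobi indices have trace bounded below. Thus $\ell$ is a linear form on a finite jet, and it extends to the rigid analytic stalk. Rescale the trivialization of $\omega$ in our chart so that $A(y)=1$. Then the jet of $A^{t/b}$ is polynomial in $t$, so $\ell$ defines a $\Lambda$-linear form on families.

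By Lemmas \ref{lem:FJ} and \ref{lem:DFJ}(ii), up to a unit of $\Lambda$ coming from the trivializations at $x_0$,
$$(\ell\otimes1)\,\mathbf{F}_k(hf)=\Theta_{\phi_0}(\zeta_0,x_0)\,\pr\big(\vartheta_{\phi'}\,H_{i,t-l}\big).$$
This holds at classical points, hence in $\mathsf{M}'$. By (\ref{eq:nonzero}) the right side is nonzero at $t=0$. Finally $\mathbf{F}_k(hf)=h\mathbf{F}_k(f)$, because $h\in G_k(\A_f^\Sigma)$. So $\mathbf{F}_k(f)\not\equiv0\pmod t$, and Proposition \ref{prop:hecke} lets us take $f$ special.
\end{proof}

\section{Proof of the Main Theorem}
Assume (Spl), (Ref) and $L(M^\vee(1),0)=0$. Take $k$ and $f$ as in Proposition \ref{prop:nonzero}. By Propositions \ref{prop:hecke} and \ref{prop:constant}, the element $\mathbf{F}_k(f)$ gives a map
$$\mathsf{M}'^\vee\longrightarrow\mathsf{M}/t^{\delta+1}\mathsf{M}$$
which is nonzero modulo $t$. Here $\mathsf{M}$ is a local summand of $\mathcal{M}^{(k)}(W_k,\ua_k)$. At its closed point $x$, the Galois representation and the eigenvalue of $U_w$ are
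$$\rho_x^{\mathrm{ss}}=M\oplus\bigoplus_{i=0}^{k-1}\epsilon^{-i}\oplus\bigoplus_{j=1}^k\psi^{-1}\epsilon^j,\qquad\mathsf{u}_{w,x}=\det\WD(D_w^+)\cdot\prod_{i=0}^{k-1}|\cdot|^{-i}.$$
From now on $\TT$ denotes the completion of the Hecke algebra of $\mathsf{M}$. It is a reduced local ring, finite and flat over $\hat\Lambda=L[[t]]$, with maximal ideal $\fm$. Let $I\subset\TT$ be the annihilator of the image of the above map. Then
\begin{equation}\label{eq:I}
t^\delta\notin I,\qquad\mathsf{T}\equiv\mathsf{T}_M+\sum_i\alpha_i+\sum_j\beta_j\pmod I.
\end{equation}
Here $\mathsf{T}_M$ is a pseudocharacter lifting $\mathrm{tr}\,M$. It comes from Proposition \ref{prop:family} for $\mathsf{M}'$, since $\TT/I$ is also a quotient of the Hecke algebra of $\mathsf{M}'$.

Let $\rho_a$ run over the irreducible constituents of $\rho_x^{\mathrm{ss}}$. They are pairwise distinct, by purity and because $M$ has distinct Hodge--Tate weights. We label the characters by $\alpha_i$ and $\beta_j$, and write $0$ for $\alpha_0=1$.

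\subsection{Selmer Groups of Characters}
Extend $\beta_j$ to the totally odd character $\theta_j=\psi^{-1}\eta^{j-1}\epsilon^{j-2t}$ of $G_F$. For a $\hat\Lambda$-module $N$ of finite length put
$$S_j(N)=\ker\Big(H^1(G_{F,\Sigma},N(\theta_j))\to\prod_{v|p}H^1(F_v,N(\theta_j))\Big).$$

\begin{lemma}\label{lem:wiles}
$S_j(N)=\mathrm{Hom}_{\hat\Lambda}(\mathcal{X}_j,N)$ for a module $\mathcal{X}_j$ of length at most $\delta_j$.
\end{lemma}

\begin{proof}
The character $\theta_j$ is nontrivial modulo $t$ on the decomposition groups above $p$, so $S_j$ is left exact. It therefore suffices to show that $\dim_LS_j(N)\leq\delta_j$ for $N=\hat\Lambda/t^e$.

The everywhere unramified classes embed in the equivariant homomorphisms from the unramified Iwasawa module of $F(\psi,\eta,\mu_{p^\infty})$ to $N(\theta_j)$. By \cite[Theorem 1.2]{Wiles}, their dimension is at most the order of the first factor in (\ref{eq:Lj}), plus one if $j=1$ and $\psi=1$. For $v\in\Sigma'$, the quotient of $H^1(F_v,N(\theta_j))$ by the unramified classes is $H^0(F_v,N(\theta_j\epsilon^{-1}))$. Its dimension is $1$ if $j=1$ and $\psi_v=1$, and $0$ otherwise. This is the order of the factor at $v$ in (\ref{eq:Lj}).

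If $j=1$ and $\psi=1$ we must gain one dimension. The cocycle $g\mapsto(\epsilon^{2t}(g)-1)/t$ has values in the Tate dual $N(\epsilon^{2t})$. At each $v\in\Sigma'$ it spans the unramified classes, since $\log_pq_v\neq0$. Global reciprocity against it gives a nontrivial linear relation on the image of $S_j(N)$ in the sum of the local quotients.
\end{proof}

\subsection{Local Conditions at $p$}
Fix $w|p$. By (Ref)(b), $\WD(D_w^+)$ and $\WD(D_w^-)$ have no common constituent. So $D_w^+$ is the direct sum of submodules $D_a^+\subset D(\rho_a)$, over the constituents $\rho_a$ of $M$. Put $D_a^+=D(\rho_a)$ for $a=\alpha_i$, and $D_a^+=0$ for $a=\beta_j$.

The Frobenius eigenvalues of the $\alpha_i$, of $M$, and of the $\beta_j$ at $t=0$ have complex absolute values $\geq1$, $q_w^{-1/2}$ and $\leq q_w^{-1}$ respectively. With (Ref)(b) this gives
\begin{equation}\label{eq:simple}
\mathsf{u}_{w,x}\text{ occurs exactly once in }{\textstyle\bigwedge^{r_w+k}}\WD(\rho_x^{\mathrm{ss}}|_{G_w})^{\mathrm{ss}}.
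\end{equation}
By (\ref{eq:HT}) and (Ref)(a) we also have $\mathcal{R}(\delta_{w,x})\simeq\bigotimes_a\det D_a^+$.

A successive extension of potentially crystalline $(\varphi,\Gamma)$-modules is \emph{of type $+$} if all its Weil constituents occur in the $D_a^+$, and \emph{of type $-$} if they all occur in the $D(\rho_a)/D_a^+$. There is no nonzero map between modules of different types. Let $\wt$ denote the sum of all Sen weights.

Let $E$ be a finite-dimensional $L$-representation of $G_{\K,\Sigma}$ whose constituents are among the $\rho_a$. Call $E$ \emph{refined} if for each $w|p$ there is a saturated de Rham submodule $D^+(E)\subset D(E)$ of type $+$, with quotient of type $-$, such that $\wt\,D^+(E)$ is the sum of the $\wt\,D_a^+$ over the constituents of $E$. The submodule $D^+(E)$ is unique and functorial.

For each minimal prime of $\TT$ choose an extension of the corresponding system of eigenvalues to the $U_w(a)$. After normalization and a finite cover, we get a Dedekind affinoid algebra $B$, with a point $x$ at which classical points accumulate. It carries a generically semisimple representation $\rho_B$ on a free module, with trace $\mathsf{T}$ and with absolutely irreducible generic summands \cite[Lemma 7.8.11]{BC}.

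\begin{lemma}\label{lem:refined}
Subquotients of refined representations are refined, and $D^+$ is exact on them. Each $\rho_B/\fm_x^e$ is refined.
\end{lemma}

\begin{proof}
Let $0\to E'\to E\to E''\to0$ be exact. Put $D^+(E')=D^+(E)\cap D(E')$, and let $D^+(E'')$ be the saturation of the image of $D^+(E)$. Both are de Rham. A proper submodule of full rank has larger $\wt$. So $\wt\,D^+(E)\geq\wt\,D^+(E')+\wt\,D^+(E'')$, with equality only if the image is saturated. Apply this along a composition series. If $E$ is refined, all the inequalities are equalities, which proves the first claim.

For the second we argue as in \cite{KPX,Berg}. Put $d_w=r_w+k$. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of $(\bigwedge^{d_w}D(\rho_B))(\delta_w^{-1})$ is a perfect complex over $B$ and commutes with base change. By Proposition \ref{prop:family}(iii), its $H^0$ has rank one. Since $B$ is Dedekind, there is a map
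$$\mathbf{v}:\mathcal{R}_B(\delta_w)\to{\textstyle\bigwedge^{d_w}}D(\rho_B)\qquad\text{with }\mathbf{v}_x\neq0.$$
It satisfies the Pl\"ucker relations, because it does so at classical points.

Filter $\bigwedge^{d_w}D(\rho_x)$ by saturated submodules with graded pieces $\bigotimes_a\bigwedge^{d_a}D(\rho_a)$. By (\ref{eq:simple}), the leading term of $\mathbf{v}_x$ maps $\mathcal{R}(\delta_{w,x})$ into the saturated submodule $\bigotimes_a\det D_a^+$. The two are isomorphic, so this map is an isomorphism. Hence $\mathbf{v}_x$ generates a direct summand, and so does $\mathbf{v}$ modulo $\fm_x^e$. By the Pl\"ucker relations it is the determinant of a $(\varphi,\Gamma)$-stable direct summand $D^+$ of $D(\rho_B/\fm_x^e)$. The fibre $D_x^+$ has determinant $\mathcal{R}(\delta_{w,x})$. So it has the required $\wt$, and by (\ref{eq:simple}) it is of type $+$ with quotient of type $-$. The same follows for $D^+$, which is a successive extension of copies of $D_x^+$.

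It remains to see that $D^+$ is de Rham. It is generated by the reductions of the contractions of $\mathbf{v}$ with elements of $\bigwedge^{d_w-1}D(\rho_B)^\vee$. Let $\mathfrak{t}$ be Fontaine's element, and let $C$ bound the $|h_{\tau,i}|$. At a fixed large cyclotomic level, consider the image of such a contraction in the finite projective $B$-module $D^+_{\mathrm{dif}}(\rho_B)/\mathfrak{t}^s$. At a classical point $y$ the contraction lies in the de Rham module $D_y^+$. So its image is killed there by $\prod_{|i|\leq C+s}(\nabla-i)$, where $\nabla$ generates $\mathrm{Lie}\,\Gamma$. By density it is killed over $B$. Thus $\nabla$ is semisimple with integer eigenvalues on $D^+_{\mathrm{dif}}(D^+)/\mathfrak{t}^s$ for every $s$. This means that $D^+$ is de Rham.
\end{proof}

\begin{lemma}\label{lem:nosplit}
No $\rho_B$ has a generic summand which is a character lifting $\alpha_0$.
\end{lemma}

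\begin{proof}
Let $\xi$ be such a character. Modulo every $\fm_x^e$ it is refined and of type $+$, hence de Rham. So its Sen weights vanish identically, and $\xi_y$ has finite order at classical points $y$. Then $\rho_y\otimes\epsilon^t$ has an eigenvalue of $\Fr_u$ of absolute value $q_u^{-t}$.

On the other hand, Lemma \ref{lem:noncusp} applies with $j<k$. By (\ref{eq:HT}) the character $\xi_i$ has all weights equal to $t-k+i\leq t-1$. The duals of the $\xi_i$ have large absolute value, and the cuspidal part has absolute values at least $q_u^{-n-2k}$. For large $t$ this is a contradiction.
\end{proof}

\subsection{The Lattice Construction}
Let $R=\TT[G_{\K,\Sigma}]/\ker\mathsf{T}$. By \cite[Theorem 1.4.4]{BC} it is a generalized matrix algebra, with idempotents $e_a$ and finite $\TT$-modules $A_{ab}$ in the total ring of fractions of $\TT$. They satisfy
$$A_{aa}=\TT,\qquad A_{ab}A_{bb'}\subset A_{ab'},\qquad A_{ab}A_{ba}\subset\fm\quad(a\neq b).$$
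By (\ref{eq:I}) and \cite[Proposition 1.5.1]{BC}, if $a$ is one of the $\alpha_i$ or $\beta_j$, then $A_{ab}A_{ba}\subset I$ for $b\neq a$, and the diagonal entry at $a$ is that character modulo $I$. For $a\neq0$ put $A'_{a0}=\sum_{b\neq a,0}A_{ab}A_{b0}$.

The module $Re_0$ embeds in a sum of completions of the $\rho_B$. By the Artin--Rees lemma and Lemma \ref{lem:refined}, all its quotients of finite length are refined.

\begin{lemma}\label{lem:arrows}
Suppose $H^1_f(\K,M)=0$.
\begin{itemize}
\item[(i)] If $a\neq0$ is not one of the $\beta_j$, then $A_{a0}=A'_{a0}$.
\item[(ii)] The $\TT$-module $N_j=A_{\beta_j0}/(A'_{\beta_j0}+IA_{\beta_j0})$ is generated by the image of a $\hat\Lambda$-linear map $\mathcal{X}_j\to N_j$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Otherwise $Re_0$ has a quotient $E$ which is a nonsplit extension of $1$ by $\rho_a$ \cite[Theorems 1.5.5 and 1.5.6]{BC}. At each $w|p$ the de Rham module $D^+(E)$ surjects onto $D(1)$. So the class of $E$ lies in $H^1_g(\K_w,\rho_a)$.

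Suppose $\rho_a\subset M$. By purity, $H^1_g=H^1_f$ above $p$ and the local cohomology vanishes away from $p$. So the class lies in $H^1_f(\K,\rho_a)=0$, a contradiction. Suppose $\rho_a=\epsilon^{-i}$ with $i\geq1$. Then $H^1_g$ vanishes above $p$ and $H^1$ vanishes away from $p$. So the class is locally trivial everywhere. By Poitou--Tate duality, such classes are dual to a subspace of $H^2(G_{\K,\Sigma},L(1+i))$, which is zero by Soul\'e's theorem \cite{Sou}. This is again a contradiction.

(ii) The entry $b(g)=e_{\beta_j}ge_0$ is a cocycle of $G_{\K,\Sigma}$ with values in $N_j(\beta_j)$, and its values generate $N_j$ over $\TT$. The corresponding extension $E$ of $\TT/I$ by $N_j(\beta_j)$ is a quotient of $Re_0$. By exactness, $D^+(E)$ maps isomorphically onto $D(\TT/I)$. So $E$ splits at every $w|p$.

We claim that the class of $b$ lies in the first summand of
$$H^1(G_{\K,\Sigma},N_j(\beta_j))=H^1(G_{F,\Sigma},N_j(\theta_j))\oplus H^1(G_{F,\Sigma},N_j(\theta_j\eta)).$$
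If $j\geq2$, the second summand is zero. Indeed, modulo $t$ the character $\theta_j\eta$ is totally even, its $H^0$ vanishes, and its $H^2$ vanishes by Soul\'e's theorem. So its $H^1$ vanishes by the Euler characteristic formula.

For $j=1$ we use the sign argument of \cite[Section 1.8]{BC}. The algebra $R$ has the anti-involution $g^\dagger=\beta_1(g)\,cg^{-1}c$. By \cite[Lemma 1.8.2]{BC} we may assume that $e_0^\dagger=e_{\beta_1}$. Let $z\in e_{\beta_1}Re_0$, and take an irreducible generic summand of some $\rho_B$ on which $e_{\beta_1}Re_0$ acts nontrivially. On it both idempotents have rank one, and $\dagger$ is the adjoint for a nondegenerate pairing. The summand stays irreducible at almost all classical points, so the pairing is symmetric by Theorem \ref{thm:galois}(i). If $v$ spans the image of $e_0$, then $\langle zv,v\rangle=\langle v,z^\dagger v\rangle=\langle z^\dagger v,v\rangle$. Hence $z^\dagger=z$ in $R$. It follows that $b(g)=\beta_1(g)b(cg^{-1}c)=-b(cgc)$ in $N_j$. Since $\theta_1(c)=-1$, this proves the claim.

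The primes above $p$ split in $\K$. So the class of $b$ lies in $S_j(N_j)=\mathrm{Hom}(\mathcal{X}_j,N_j)$. Let $N'$ be the quotient of $N_j$ by the $\TT$-span of the image of this map. The pushout of $E$ to $N'$ splits. A splitting contains the image of $e_0$, which generates the module over $R$. So $N'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $H^1_f(\K,M)=0$. Write $\mathcal{X}_j=\bigoplus_i\hat\Lambda/t^{d_{j,i}}$. By Lemma \ref{lem:wiles}, $\sum_{j,i}d_{j,i}\leq\delta$. Lift the images of the generators to elements $x_{j,i}\in A_{\beta_j0}$, and for $a\neq0$ put $C_a=\sum_{j,i}A_{a\beta_j}x_{j,i}$. By Lemma \ref{lem:arrows},
$$A_{a0}\subset C_a+\sum_{b\neq a,0}A_{ab}A_{b0}+\fm A_{a0}.$$
Iterate this inclusion. A long product $A_{ab}A_{bb'}\cdots A_{b''0}$ repeats an index, so it lies in $\fm A_{a0}$. By Nakayama's lemma, $A_{a0}=C_a$ for all $a\neq0$.

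Suppose that all $x_{j,i}$ vanish at a minimal prime of $\TT$. Then all $A_{a0}$ vanish there, and the diagonal entry at $0$ is a character lifting $\alpha_0$ which occurs in $\rho_B$. This is excluded by Lemma \ref{lem:nosplit}. So the vector $\mathbf{x}=(x_{j,i})$ is nonzero at every minimal prime.

By the definition of $N_j$ and the equalities $A_{a0}=C_a$,
$$t^{d_{j,i}}x_{j,i}\in A'_{\beta_j0}+IA_{\beta_j0}\subset\sum_{i'}I\,x_{j,i'}+\sum_{j'\neq j}\sum_{i'}A_{\beta_j\beta_{j'}}\,x_{j',i'}.$$
So $\mathbf{x}$ is killed by a square block matrix $\mathbf{Z}$. Its $(j,j)$ block has entries in $\TT$ and is congruent to $\mathrm{diag}(t^{d_{j,i}})$ modulo $I$. For $j\neq j'$ its $(j,j')$ block has entries in $A_{\beta_j\beta_{j'}}$. Since $\TT$ is reduced, $\det\mathbf{Z}=0$.

Expand the determinant and decompose each permutation into cycles. The product of the entries along a cycle lies in $\TT$. If the cycle meets two blocks $j\neq j'$, it lies in $A_{\beta_j\beta_{j'}}A_{\beta_{j'}\beta_j}\subset I$. Hence
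$$0=\det\mathbf{Z}\equiv t^{\sum d_{j,i}}\pmod I.$$
So $t^\delta\in I$, which contradicts (\ref{eq:I}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We verify (Ref) in each case.

(i) Take $D_w^+$ from the Panchishkin subrepresentation. Its Frobenius slopes are negative and those of the quotient are non-negative. This gives (b).

(ii) Up to a twist of finite order, $M|_{G_w}$ is crystalline. We may assume $0<r_\tau<n$, and then the Frobenius eigenvalues are distinct. Some $r_\tau$ eigenvectors span a complement of $\mathrm{Fil}^0$, and they define $D_w^+$ by \cite{Ber}. Condition (b) holds by assumption.

(iii) Let $\mathcal{G}$ be the identity component of the Zariski closure of the image of $G_\K$ in $\GL(M)$. The extension $\K^\circ/\K$ cut out by the component group is independent of $(p,\iota)$, by a theorem of Serre \cite[Lemma 5.3.1]{BLGGT}. For a place $w$ where $\Pi$ and $\chi$ are unramified and which splits completely in $\K^\circ$, let $e_r(w)$ be the number of distinct products of $r$ Satake parameters. Let $e_r$ be its maximum. By Chebotarev's theorem, $e_r$ is the number of distinct weights of $\mathcal{G}$ on $\bigwedge^rM$, for every $(p,\iota)$. Moreover $e_r(w)=e_r$ for all $r$ outside a set of density zero. We have $e_1=n$, because the Hodge--Tate weights are distinct.

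Let $p$ be odd and completely split in $\K^\circ$, with all $w|p$ unramified and outside this exceptional set. Identify $D_{\mathrm{cris}}$ with the standard fibre functor on representations of $\mathcal{G}$. The crystalline Frobenius lies in $\mathcal{G}$ and has distinct eigenvalues, so it lies in a maximal torus $\mathcal{T}$. The Weyl translates of the big cell cover the flag variety. Hence the Hodge filtration is the translate of the filtration of a cocharacter $\lambda$ of $\mathcal{T}$ by an element of the opposite unipotent radical. That radical preserves the sum $N^+$ of the negative weight spaces of $\lambda$. So $N^+$ is a Frobenius-stable complement of $\mathrm{Fil}^0$.

The weight of $\det N^+$ is the unique $\lambda$-minimal weight of the exterior power, so it has multiplicity one. Distinct weights take distinct values on the Frobenius, since $e_r(w)=e_r$. This gives (b).
\end{proof}

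\end{document}
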